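\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\fS}{\mathfrak S}
\newcommand{\hq}{\hat q}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Hol}{{\rm TrHol}}
\newcommand{\wri}{{\rm wr}}
\newcommand{\sgn}{{\rm sgn}}
\newcommand{\Crit}{{\rm Crit}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BC}{\mathbb C}
\newcommand{\til}[1]{\widetilde{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{${\rm SL}_n$ quantum trace via writhe, and strong positivity}
\author{Claude}
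\date{Autonomous unpublished manuscript}

\begin{abstract}
The trace of monodromy of an ${\rm SL}_n$ local system on a triangulated surface has two known quantizations in Fock-Goncharov coordinates. One is the L\^e-Yu quantum trace on the skein algebra. The other is Gabella's quantum holonomy, a sum over lifts to an $n$-fold branched cover weighted by writhe. Kim, L\^e and Son identified the two for $n=2$. We identify them for every $n$ and every stated web, up to an explicit twist. We then prove that for disjoint simple loops colored by arbitrary irreducible representations, every coefficient of the resulting Laurent polynomial is the character of a representation of ${\rm SU}(2)$. This is the strong positivity conjectured by Gaiotto, Moore and Neitzke, for these line defects and for every ideal triangulation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quantization of higher Teichm\"uller space}

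Let $\fS$ be an oriented punctured surface with an ideal triangulation $\Delta$, and let $n\ge2$. Fock and Goncharov \cite{FG} attach to $\Delta$ a coordinate system on the moduli space of framed ${\rm PGL}_n$ local systems on $\fS$. The trace of monodromy along a loop is a Laurent polynomial in the $n$-th roots of these coordinates. After quantization the roots generate a quantum torus $\cZ_\Delta$, which has a basis of Weyl-ordered monomials $Z^k$. To quantize the trace one has to replace each of its integer coefficients by a Laurent polynomial in $q$. In physics these Laurent polynomials are the framed protected spin characters of a line defect \cite{GMN1}.

\subsection{The quantum trace and the quantum holonomy}

One solution comes from skein theory. Bonahon and Wong \cite{BW} constructed a homomorphism $\Tr_\Delta$ from the ${\rm SL}_2$ skein algebra to $\cZ_\Delta$. The case $n=3$ was treated by Douglas \cite{Do} and Kim \cite{Kim}, and the general case by L\^e and Yu \cite{LY}, on the basis of the stated skein algebras of L\^e and Sikora \cite{LS}.

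Another solution comes from spectral networks. Following Galakhov, Longhi and Moore \cite{GLM}, Gabella \cite{G} lifts a loop to an $n$-fold branched cover of $\fS$, allowing detours around the branch points. He weights each lift by its writhe, and inserts R-matrices where strands exchange their elevations. We write $\Hol_\Delta$ for the result.

For $n=2$, Kim, L\^e and Son \cite{KLS} made Gabella's construction rigorous and showed that it agrees with $\Tr_\Delta$ up to a twist. Korinman and Quesney \cite{KQ} gave a related description of $\Tr_\Delta$, and Panitch and Park \cite{PP} compared it with the $q$-nonabelianization map of Neitzke and Yan \cite{NY}. These results are also for $n=2$, and higher rank is raised as a problem in \cite{PP}. Maps to skein modules of covers of higher degree are studied in \cite{NY2,ELPS}. We know of no comparison of these maps, or of Gabella's, with the ${\rm SL}_n$ quantum trace.

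\subsection{Results}

Our first result removes the restriction $n=2$ from the main theorem of \cite{KLS}, and allows webs in place of tangles.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
For every $n\ge 2$, every triangulated surface, possibly with boundary, and every stated web diagram $K$,
$$
\Tr_\Delta(K)=q^{-\wri(K)/n}\,q^{\cC(K)}\,\Hol_\Delta(K).
$$
Here $\wri(K)$ is the writhe, and $\cC(K)$ is an explicit sum over pairs of endpoints of $K$. In particular, the two quantizations agree on simple loops.
\end{theorem}

Gaiotto, Moore and Neitzke \cite{GMN1} conjectured that framed protected spin characters are characters of representations of ${\rm SU}(2)$. This means that they are sums of quantum integers $[d]=(q^d-q^{-d})/(q-q^{-1})$ with $d\ge1$. They call this property \emph{strong positivity}. Gabella \cite[Theorem 1]{G} asserts the weaker properties of positivity and symmetry under $q\leftrightarrow q^{-1}$. As noted in \cite{KLS}, his argument for positivity is incomplete; for $n=2$ positivity is proved in \cite{CKKO}. Our second result is the strong form, in every rank and for every color.

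\begin{theorem}[Theorem \ref{thm:positivity}]\label{intro:pos}
Let $\gamma_1,\dots,\gamma_c$ be disjoint, oriented, noncontractible simple loops, each colored by an irreducible representation of ${\rm SL}_n$. In the quantum trace of this colored multicurve, the coefficient of each $Z^k$ is a sum of quantum integers $[d]$, with all $d$ of the same parity.
\end{theorem}

The analogous property of quantum cluster monomials is a theorem of Davison \cite{Da}. For quantum theta functions it is a conjecture of Davison and Mandel \cite[Conjecture 1.4]{DM}, which they prove for acyclic quivers; see also the recent survey \cite{Da2}. We make no positivity claim for webs with vertices, or for cluster charts that do not come from triangulations.

\subsection{The proofs}

For Theorem \ref{intro:main} we cut the surface into triangles and biangles, as in \cite{KLS}, and we treat the biangles by their method. In a triangle, their case-by-case computation is replaced by a projection formula for the intersection form of the cover. We use Goncharov's model of the cover \cite{Go}, and the idea of Goncharov and Kenyon \cite{GK} that the cluster Poisson form is an intersection form.

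For Theorem \ref{intro:pos} we show that the coefficients are Poincar\'e polynomials of vanishing cycle cohomology on a quiver Grassmannian. The hard Lefschetz theorem then applies by the argument of Davison \cite{Da}. Framed quivers and localization have been used to compute spin characters of line defects in physics; see Cirafici \cite{Ci}. There are three main steps.
\begin{enumerate}
\item Because the curves have no crossings, the quiver Grassmannian is open and closed in the critical locus of a potential.
\item The cohomology and the quantum trace obey the same recursion under infinite cyclic covers of the surface. A tower of such covers separates all the strands. This use of towers is borrowed from Louder and Wilton \cite{LW}.
\item Colors correspond to the monodromy that permutes parallel copies of a loop. A similar monodromy for Hessenberg varieties is studied in \cite{BC}.
\end{enumerate}

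\section{Quantum higher Teichm\"uller theory}

\subsection{Triangulated surfaces}

From now on $\fS$ is a compact oriented surface, not necessarily connected, minus a finite set of marked points that meets every boundary circle. The components of $\partial\fS$ are the \emph{boundary arcs}. We orient them counterclockwise, so that the surface lies on their left. For distinct points $x,y$ of one boundary arc, put $\sgn(x,y)=1$ if $x$ precedes $y$, and $\sgn(x,y)=-1$ otherwise.

An ideal triangulation $\Delta$ presents $\fS$ as a union of ideal triangles with some sides glued in pairs. Self-folded triangles are allowed. The \emph{split triangulation} is obtained by thickening each edge of $\Delta$ to a \emph{biangle}, a disc with two marked points on its boundary.

\subsection{The Fock-Goncharov algebra}

We identify each triangle with
$$
T=\{(\xi_1,\xi_2,\xi_3)\in\mathbb R_{\ge0}^3:\ \xi_1+\xi_2+\xi_3=n\}.
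$$
Its corners $v_1,v_2,v_3$, where $\xi_i(v_i)=n$, are in counterclockwise order, and we draw $v_1$ at the top. The lines $\xi_i\in\BZ$ divide $T$ into small upward and downward triangles. Orient the small edges counterclockwise around the upward triangles, and call them \emph{arrows}. They have three directions,
$$
\alpha_1=(0,-1,1),\qquad \alpha_2=(1,0,-1),\qquad \alpha_3=(-1,1,0).
$$
Give an arrow weight $1$ if it lies in $\partial T$, and weight $2$ otherwise. For functions $h,h'$ on the lattice points of $T$, corners included, put
$$
Q(h,h')=\sum_{v\to w}{\rm weight}(v\to w)\,\big(h(v)h'(w)-h(w)h'(v)\big).
$$

\begin{definition}[Fock-Goncharov algebra; \cite{FG,LY}]
Let $\hq$ be a variable and $q=\hq^{\,2n^2}$. Let $V_\Delta\subset\fS$ be the set of lattice points of all triangles, marked points excluded. For $k:V_\Delta\to\BZ$ and a triangle $t$, let $k_t$ be the pull-back of $k$ to $t$, extended by zero at the corners. The algebra $\cZ_\Delta$ has the $\BZ[\hq^{\pm1}]$-basis $\{Z^k\}$ and the product
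$$
Z^kZ^{k'}=\hq^{\,\sum_tQ(k_t,k'_t)}Z^{k+k'}.
$$
It embeds in the tensor product of the algebras of the triangles by $Z^k\mapsto\bigotimes_tZ^{k_t}$.
\end{definition}

\section{L\^e-Yu quantum trace}

We recall what we need from \cite{LS,LY}, translated into the conventions fixed here.

\subsection{Webs and skein algebra}

\begin{definition}[stated web diagram]
A \emph{web diagram} $K$ in $\fS$ consists of oriented loops and an oriented graph, drawn with finitely many over- and under-crossings. Each vertex of the graph is an $n$-valent sink, an $n$-valent source, or a univalent \emph{endpoint} on $\partial\fS$. The endpoints on each boundary arc carry a total order $\prec$, called \emph{elevation}. A \emph{state} is a map $s:\partial K\to\{1,\dots,n\}$. The \emph{writhe} $\wri(K)$ is the sum of the signs of the crossings.
\end{definition}

Diagrams without sinks and sources represent the oriented VH-tangles of \cite{KLS}. The stated skein algebra of \cite{LS} is spanned by stated web diagrams, and the product $KK'$ is $K$ stacked above $K'$. One of its relations is
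\begin{equation}\label{eq:skein}
q^{1/n}K_+-q^{-1/n}K_-=(q-q^{-1})K_0 .
\end{equation}
The class of a diagram is invariant under framed Reidemeister moves. It is also invariant under the \emph{boundary exchange}, which slides two adjacent endpoints past each other and creates one crossing, with the higher strand on top.

Divide each boundary arc into $n$ small edges. In a biangle we match the small edges of one side with those facing them on the other. A state $i$ at an endpoint $x$ selects the $i$-th small edge from the left, as seen by someone following the orientation of the strand. We call this small edge the \emph{sheet} of $x$. Put $o(x)=1$ if the strand leaves the surface at $x$, and $o(x)=-1$ if it enters. If $x$ has sheet $j$, its \emph{weight} is
$$
\mu(x)=o(x)\Big(\epsilon_j-\frac1n\sum_i\epsilon_i\Big),
$$
where the $\epsilon_i$ are an orthonormal basis indexed by the sheets. Thus
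$$
(\mu(x),\mu(y))=o(x)o(y)\,(\delta_{xy}-1/n),
$$
where $\delta_{xy}$ is $1$ if $x$ and $y$ have the same sheet, and $0$ otherwise.

\subsection{Biangle quantum trace}

Let $R$ be the operator on the span of pairs of states given by
$$
R(i,j)=q^{\delta_{ij}}(j,i)+\delta_{i<j}\,(q-q^{-1})\,(i,j).
$$
The stated skein algebra of a biangle $B$ has a counit $\Tr_B$. Its values are the matrix entries of the Reshetikhin-Turaev invariant.

\begin{proposition}[\cite{LS}]\label{prop:biangle}
The map $\Tr_B$ is an algebra homomorphism to $\BZ[\hq^{\pm1}]$ with the following properties.
\begin{enumerate}
\item Cut $B$ into two biangles and order the new endpoints in any way. Then $\Tr_B(K)$ is the sum, over the states of the new endpoints, of the product of the values of the two pieces.
\item $\Tr_B(K)=0$ unless $\sum_{x\in\partial K}\mu(x)=0$.
\item A strand joining the two sides has value $1$ if its two states agree, and $0$ otherwise.
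\item Consider a positive crossing of two strands running from one side to the other, with the left endpoint the higher one on both sides. Its matrix is $q^{-1/n}R$, from initial states to terminal states, both listed from left to right.
\item Consider a simple arc with both endpoints $x,y$ on one side, where $x$ precedes $y$. Its value is $\delta_{xy}\big(q^{(n-1)/2n}(-q)^{n-s(y)}\big)^{\pm1}$, with the upper sign when $y\prec x$.
\item Consider a sink or source whose edges all end on one side, with elevations decreasing along that side. Let $\sigma$ be the sequence of its states. Its value is $(-1)^{\binom n2}q^{(n-1)/4}(-q)^{\ell(\sigma)}$ if $\sigma$ is a permutation, of length $\ell(\sigma)$, and $0$ otherwise.
\end{enumerate}
\end{proposition}

\subsection{State-sum formula}

Let $\Gamma\subset T$ be the trivalent graph dual to the small triangles. It has one leg ending on each small edge of $\partial T$. A \emph{segment} is an oriented simple arc joining two different sides of a triangle, and hence going around one corner.

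\begin{definition}[admissible path]
Let $r$ be a segment around $v_i$. An \emph{admissible path} for $r$ is a path $p$ in $\Gamma$ from the initial side of $r$ to its terminal side, which moves in the direction of $r$ inside each strip $j-1\le\xi_i\le j$, and changes strip only toward $v_i$. Its first and last legs determine sheets, and hence states, at the two ends of $r$. Let $h_p$ be the indicator function of the lattice points to the left of $p$, and put
$$
k(p)=n\,h_p-\sum_{j=1}^3h_p(v_j)\,\xi_j .
$$
\end{definition}

The function $k(p)$ vanishes at the corners and on the side not met by $r$. Along a side containing an end $x$ of $r$, its successive increments are the coordinates of $n\mu(x)$.

A web diagram is in \emph{good position} if it meets each triangle of the split triangulation in segments, and the segments in each triangle are totally ordered by elevation, compatibly with their crossings. Any diagram can be put in good position by an isotopy of $\fS$ and a choice of orders. We write $K_B$ for the part of $K$ in a biangle $B$.

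\begin{proposition}[state-sum formula; \cite{LY}]\label{prop:statesum}
The quantum trace $\Tr_\Delta$ is an algebra homomorphism from the stated skein algebra of $\fS$ to $\cZ_\Delta$. For a stated diagram $K$ in good position,
$$
\Tr_\Delta(K)=\sum_{(p_r)}\ \prod_B\Tr_B(K_B)\ \bigotimes_t\ \prod_{r\subset t}Z^{k(p_r)} .
$$
The sum is over all choices of an admissible path $p_r$ for each segment $r$. These paths supply the missing states of the $K_B$. The last product is in order of decreasing elevation.
\end{proposition}

This is the reduced $X$-version trace of \cite{LY}. The formula combines its definition by cutting, the counit property of $\Tr_B$, and its value on a single segment \cite[Theorem 10.5]{LY}.

\section{Gabella's quantum holonomy}

We formulate the construction of \cite{G} in the way \cite{KLS} do for $n=2$. As there, the monomials are normalized for ${\rm SL}_n$, and cups and caps are given the values that isotopy invariance requires. The parameter $q$ of \cite{KLS} is our $q^{-1}$.

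\subsection{Branched $n$-fold cover}

The following is a concrete form of the spectral cover of \cite{GMN2,Go}.

\begin{definition}[branched cover]
For $1\le i\le3$ and $1\le j\le n$, and for $a\in\BZ_{\ge0}^3$ with $a_1+a_2+a_3=n-1$, put
$$
D_{i,j}=\{\xi\in T:\xi_i\ge j-\tfrac13\},\qquad
E_a=\{\xi\in T:\xi_i\le a_i+\tfrac23\text{ for all }i\}.
$$
Let $\til T$ be the disjoint union of these pieces, with $E_a$ glued to $D_{i,a_i+1}$ along its side $\xi_i=a_i+\frac23$, for each $i$. Let $\pi:\til T\to T$ be the evident map.
\end{definition}

At the center of a small downward triangle, three pieces $D$ of angle $180^\circ$ alternate with three pieces $E$ of angle $60^\circ$. These $\binom n2$ centers are therefore simple branch points, and $\pi$ is a covering elsewhere. Near $v_i$ its $n$ sheets are $D_{i,1},\dots,D_{i,n}$. A side of $T$ has $n$ lifts, indexed by its small edges: the lift belonging to a small edge is the one which lies in a piece $E_a$ over the midpoint of that edge. Gluing according to this indexing, and taking trivial covers of the biangles, we obtain an $n$-fold branched cover of $\fS$.

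The graph $\Gamma$ lifts homeomorphically to a graph $\til\Gamma$ in the union of the $E_a$. The cyclic order of edges is preserved at the center of an upward triangle. It is reversed at a branch point, since consecutive edges there are $240^\circ$ apart. The complement of $\til\Gamma$ consists of $3n$ discs, one for each $D_{i,j}$, and each disc contains one lift of a corner.

\begin{definition}[walls and Gabella lifts]
The \emph{walls} are the straight segments from the branch points to the three corners. A wall from a branch point on the line $\xi_i=j-\frac13$ to $v_i$ has \emph{type} $j$. Its two lifts through the ramification point end in $D_{i,j}$ and $D_{i,j+1}$. The \emph{detour} along this wall goes from $D_{i,j}$ to $D_{i,j+1}$ through the ramification point.

Let $r$ be a segment, drawn close to its corner $v_i$. A \emph{Gabella lift} of $r$ starts on any sheet and follows $r$. Whenever it meets a wall of type $j$ while in $D_{i,j}$, it may take the detour. For a segment in any other position, we slide the endpoints of the lift along the lifted sides.
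\end{definition}

There are $n-j$ walls of type $j$ at each corner, as in the minimal spectral networks used in \cite{G}. The opposite convention for the direction of detours amounts to reversing the orientation of all curves.

\begin{lemma}\label{lem:lifts}
Gabella lifts of $r$ are embedded arcs. Up to homotopy with endpoints sliding along the sides, they are the lifts to $\til\Gamma$ of the admissible paths for $r$, and each path occurs once.
\end{lemma}

\begin{proof}
Take $i=1$. The path of $\til\Gamma$ over the strip $j-1\le\xi_1\le j$ bounds the disc containing $D_{1,j}$. It is therefore homotopic to the lift of $r$ in $D_{1,j}$. It passes through the branch points on the line $\xi_1=j-\frac13$. From each of them an edge leads to the next strip, and taking this edge is homotopic to taking the detour.

It remains to compare the orders in which these choices occur. Put $l=n-1-j$. The ratio $\xi_3/(\xi_2+\xi_3)$ is constant on each wall. It equals $(b+\frac23)/(l+\frac43)$, $0\le b\le l$, on the walls of type $j$, and $(b+\frac23)/(l+\frac13)$, $0\le b<l$, on those of type $j+1$. These numbers interlace strictly. So $r$ meets the two types alternately, just as the edges entering and leaving the next strip alternate. In particular the two walls that a lift uses on any one sheet are disjoint, and the lift is embedded.
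\end{proof}

\subsection{Biangle quantum holonomy}

\begin{proposition}[Gabella's biangle factor]\label{prop:G}
There is a unique map $G$ from stated web diagrams in a biangle to $\BZ[q^{\pm1}]$ with the following properties.
\begin{enumerate}
\item[\rm(G1)] It is invariant under isotopy and framed Reidemeister moves, and obeys the cutting rule of Proposition \ref{prop:biangle}(1).
\item[\rm(G2)] If $K$ and $K'$ are separated by an arc joining the two sides, and $K$ is higher than $K'$ on both sides, then $G(K\cup K')=G(K)G(K')$.
\item[\rm(G3)] A boundary exchange of endpoints $x,y$ which creates a crossing of sign $\pm1$ multiplies $G$ by $q^{\pm\delta_{xy}}$.
\item[\rm(G4)] On the diagrams of Proposition \ref{prop:biangle}(3)--(6), $G$ has the values listed there, with the factors $q^{-1/n}$, $q^{(n-1)/2n}$ and $q^{(n-1)/4}$ omitted.
\end{enumerate}
Moreover $G(K)=0$ unless $\sum_{x\in\partial K}\mu(x)=0$.
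\end{proposition}

Thus a crossing is given by the R-matrix of $\mathcal U_q(\mathfrak{gl}_n)$, and (G3) counts a new crossing exactly when it lifts to the cover. The proof is in \S\ref{subsec:biangle}.

\subsection{Quantum holonomy}

\begin{definition}[Gabella quantum holonomy]
Let $K$ be a stated web diagram in good position. A \emph{Gabella lift} $\til K$ is a choice of a Gabella lift $\til r$ of each segment $r$. Its writhe $\wri(\til K)$ is the sum of the algebraic intersection numbers $\til r\cdot\til r\,'$ in the cover, over all pairs $r\succ r'$ of segments in a common triangle. Let $p_r$ be the admissible path corresponding to $\til r$, and put $k(\til K)_t=\sum_{r\subset t}k(p_r)$. Define
$$
\Hol_\Delta(K)=\sum_{\til K}q^{\wri(\til K)}\prod_BG(K_B)\ Z^{k(\til K)} .
$$
\end{definition}

In a nonzero term the weights are conserved in each biangle. So the functions $k(\til K)_t$ agree along the edges of $\Delta$, and $Z^{k(\til K)}$ lies in $\cZ_\Delta$. Equation \eqref{eq:prym} below describes $k(\til K)$ in terms of the homology class of the lift.

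\section{Equality of the two constructions}

\subsection{Statement of the main theorem}

\begin{definition}[boundary correction]
For a stated web diagram $K$, put
$$
\cC(K)=\frac12\sum_{x\prec y}\sgn(x,y)\,(\mu(x),\mu(y)),
$$
where the sum is over pairs of endpoints on a common boundary arc.
\end{definition}

\begin{theorem}[main theorem]\label{thm:main}
For every $n\ge2$ and every stated web diagram $K$ in good position on a triangulated surface,
$$
\Tr_\Delta(K)=q^{-\wri(K)/n+\cC(K)}\,\Hol_\Delta(K).
$$
\end{theorem}

For $n=2$ and $q=\omega^{-4}$, the twist is the factor $\omega^{2\wri+\partial\cC}$ of \cite{KLS}. The twist does not involve $\Delta$, so properties of $\Tr_\Delta$ pass to $\Hol_\Delta$.

\begin{corollary}
The element $\Hol_\Delta(K)$ does not depend on the choice of good position, and it is invariant under framed Reidemeister moves. Under a change of triangulation it transforms by the quantum coordinate change isomorphisms of \cite{LY,KW}.
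\end{corollary}

\subsection{Triangle factors}

Let $F$ be a surface with boundary arcs, and let $a,a'$ be unions of oriented proper curves in general position. Put
\begin{equation}\label{eq:form}
\la a,a'\ra=a\cdot a'-\frac12\sum_{x\in\partial a,\ y\in\partial a'}\sgn(x,y)\,o(x)o(y),
\end{equation}
where $x$ and $y$ lie on a common boundary arc. When two endpoints slide past each other, the changes in the two terms cancel. Hence $\la a,a'\ra$ is the mean of two intersection numbers: the one in which the endpoints of $a$ precede those of $a'$ on every boundary arc, and the one in which they follow. So \eqref{eq:form} is a skew form on $H_1(F,\partial F)$.

This form is additive under cutting along ideal arcs, because the new boundary terms cancel in pairs. For our cover it satisfies the projection formula
\begin{equation}\label{eq:proj}
\la\pi^*a,z\ra=\la a,\pi_*z\ra ,
\end{equation}
where $\pi^*a$ is the full preimage of $a$. Indeed, the crossings and the pairs of endpoints on the two sides of \eqref{eq:proj} correspond bijectively.

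In an ideal triangle, let $c_i$ be the arc going counterclockwise around the $i$-th corner. Then \eqref{eq:form} gives
\begin{equation}\label{eq:half}
\la c_1,c_2\ra=\la c_2,c_3\ra=\la c_3,c_1\ra=\tfrac12 .
\end{equation}

Each lattice point $v$ of $T$ lies in one face of $\Gamma$. Let $z_v$ be the lift to $\til\Gamma$ of the part of $\Gamma$ bounding this face, oriented counterclockwise. For a function $h$, put $z_h=\sum_vh(v)z_v$. Then $z_{h_p}$ is the lift of the path $p$. We also have
$$
\pi_*z_h=\sum_ih(v_i)\,c_i,\qquad z_{\xi_i}=\pi^*c_i .
$$
The second formula holds because $\xi_i$ is the sum of the indicator functions of the sets $\{\xi_i\ge j\}$, and the $j$-th of these gives the lift of $c_i$ in $D_{i,j}$. It follows that if $\til r$ is the Gabella lift corresponding to $p$, then
\begin{equation}\label{eq:prym}
z_{k(p)}=n\,\til r-\pi^*r .
\end{equation}

\begin{lemma}[cf.\ \cite{GK}]\label{lem:form}
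For all $h,h'$ we have $\la z_h,z_{h'}\ra=\frac12Q(h,h')$. In particular, $Q(\xi_i,h)=0$ if $h$ vanishes at the corners.
\end{lemma}

\begin{proof}
Across each inner edge of $\til\Gamma$, draw an ideal arc joining the lifted corners in the two adjacent discs. These arcs cut $\til T$ into ideal triangles, one for each small triangle of $T$. By \eqref{eq:half}, a small upward triangle contributes $\frac12\sum(h(v)h'(w)-h(w)h'(v))$, summed over its counterclockwise edges $v\to w$. For a downward triangle the cyclic order is reversed, so the sum is over its clockwise edges. In both cases these edges are the arrows. An interior arrow is counted twice and a boundary arrow once, which proves the first claim. The second follows from \eqref{eq:proj}, since $\pi_*z_h=0$.
\end{proof}

\begin{lemma}[triangle factors]\label{lem:triangle}
Let $r\succ r'$ be segments in a triangle, with Gabella lifts $\til r,\til r\,'$ and corresponding paths $p,p'$. Then
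$$
\frac{1}{2n^2}\,Q\big(k(p),k(p')\big)=\til r\cdot\til r\,'-\frac1n\,r\cdot r'+\cC(r\cup r').
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:form}, \eqref{eq:prym}, \eqref{eq:proj} and $\pi_*\pi^*=n$, the left side equals
$$
\frac1{n^2}\la n\til r-\pi^*r,\ n\til r\,'-\pi^*r'\ra=\la\til r,\til r\,'\ra-\frac1n\la r,r'\ra .
$$
Expand both terms by \eqref{eq:form}. Endpoints $x\in\partial r$ and $y\in\partial r'$ on a common side lift to a common side exactly when $\delta_{xy}=1$. So this pair contributes $-\frac12\sgn(x,y)\,o(x)o(y)(\delta_{xy}-1/n)$. As $y\prec x$, this is its contribution to $\cC(r\cup r')$.
\end{proof}

\subsection{Biangle factors}\label{subsec:biangle}

\begin{proof}[Proof of Proposition \ref{prop:G}]
We first prove uniqueness and integrality. Fix one marked point of the biangle. By (G3) we may assume that on both sides the elevation decreases with the distance from this point. Isotope the diagram so that at each crossing both strands run across the biangle with that point on their left. Isotope it also so that all edges at a vertex lead toward the side required in Proposition \ref{prop:biangle}(6). Now cut the biangle into thin layers, and order the new endpoints by the same rule. By (G1) and (G2), the value of $G$ is computed from those in (G4) and from $R^{-1}$. All of these are defined over $\BZ[q^{\pm1}]$.

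For existence, put
\begin{equation}\label{eq:G}
G(K)=q^{\wri(K)/n-\cC(K)}\,\Tr_B(K).
\end{equation}
Conservation of weights is inherited from $\Tr_B$. Both $\wri$ and $\cC$ are invariant under the moves in (G1). Both are additive under cutting, since the two copies of the cut have opposite orientations. This gives (G1).

In (G2), let $\mu$ and $\mu'$ be the total weights of $K$ and $K'$ on one side. We may assume that they are $-\mu$ and $-\mu'$ on the other side, since otherwise both sides of (G2) vanish. The mixed pairs then contribute $\pm\frac12(\mu,\mu')$ to $\cC$ on one side and the opposite amount on the other. So (G2) follows from the multiplicativity of $\Tr_B$.

In (G3), the exchange changes $\wri$ by $\pm1$. By the invariance of \eqref{eq:form} under sliding, it changes $\cC$ by $\mp(\delta_{xy}-1/n)$. So $G$ is multiplied by $q^{\pm\delta_{xy}}$.

Finally consider the nonzero entries in Proposition \ref{prop:biangle}(3)--(6). The pair $(\wri,\cC)$ equals $(0,0)$, $(1,0)$, $(0,\pm\frac{n-1}{2n})$ and $(0,\frac{n-1}4)$ respectively. This gives (G4).
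\end{proof}

\subsection{End of the proof of the main theorem}

By Lemma \ref{lem:lifts}, the sums defining $\Tr_\Delta(K)$ and $\Hol_\Delta(K)$ have the same index set. Fix a lift $\til K$, and let $K_t$ be the part of $K$ in the triangle $t$. We have
$$
\prod_{r\subset t}Z^{k(p_r)}=\hq^{\,\sum_{r\succ r'}Q(k(p_r),k(p_{r'}))}\,Z^{k(\til K)_t}.
$$
Apply Lemma \ref{lem:triangle} in each triangle and \eqref{eq:G} in each biangle. The term of $\Tr_\Delta(K)$ is then the term of $\Hol_\Delta(K)$ multiplied by $q$ to the power
$$
\sum_t\Big(\cC(K_t)-\frac{\wri(K_t)}n\Big)+\sum_B\Big(\cC(K_B)-\frac{\wri(K_B)}n\Big).
$$
By additivity under cutting, this exponent is $\cC(K)-\wri(K)/n$. \qed

\section{Strong positivity}

\subsection{Statement}

In this section we extend scalars to $\BQ(\hq)$. By \eqref{eq:skein}, the positive crossings multiplied by $q^{1/n}$ satisfy the relations of the Hecke algebra, with eigenvalues $q$ and $-q^{-1}$. Let $\gamma$ be an oriented simple loop and $\lambda$ a partition of $m$. Let $\gamma[s_\lambda]$ be the skein made of $m$ parallel copies of $\gamma$, with a primitive idempotent of type $\lambda$ inserted. Here $(1^m)$ corresponds to the eigenvalue $-q^{-1}$. This is the usual coloring of $\gamma$ by the irreducible representation of highest weight $\lambda$.

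Closing up along $\gamma$ is a trace on the Hecke algebra, and tensor products of idempotents decompose by the Littlewood-Richardson rule. Hence $s_\lambda\mapsto\gamma[s_\lambda]$ extends to a homomorphism from the ring of symmetric functions.

\begin{theorem}[strong positivity]\label{thm:positivity}
Let $\gamma_1,\dots,\gamma_c$ be disjoint, oriented, noncontractible simple loops in a triangulated surface, and let $\lambda_1,\dots,\lambda_c$ be partitions. For every $n\ge2$, the coefficient of each $Z^k$ in
$$
\Tr_\Delta\big(\gamma_1[s_{\lambda_1}]\cdots\gamma_c[s_{\lambda_c}]\big)
$$
is a sum, possibly empty, of quantum integers $[d]$ with $d\ge1$, all of the same parity. In particular, this holds for the coefficients of $\Hol_\Delta(\gamma_1\cup\dots\cup\gamma_c)$.
\end{theorem}

We fix some notation. Isotope $\gamma=\bigcup\gamma_j$ so that the edges of $\Delta$ cut it into segments. Call $\gamma$ \emph{thin} if no triangle contains two of its segments. Put $m_j=|\lambda_j|$, and let $K$ be the multicurve made of $m_j$ parallel copies of each $\gamma_j$. The group $\Pi=\prod_jS_{m_j}$ permutes these copies.

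A \emph{juncture} is a point where $K$ meets an edge of $\Delta$. For a juncture $x$, let $v(x)$ be the leftmost point of $V_\Delta$ on that edge, as seen when following $K$. Name the ends $r^-,r^+$ of a segment $r$ so that the motion from $r^-$ to $r^+$ has the corner on its left. Thus $K$ runs from $r^-$ to $r^+$ in a left turn, and from $r^+$ to $r^-$ in a right turn.

Let $p_r^0$ be the admissible path with state $1$ at both ends. It has no detours. The functions $\sum_{r\subset t}k(p_r^0)$, where $r$ runs over the segments of $K$, glue to a function $k^0$ on $V_\Delta$.

\subsection{A quiver representation attached to the multicurve}

Let $\Theta$ be the quiver with vertex set $V_\Delta$ formed by the arrows of all the triangles. A small edge on an internal edge of $\Delta$ gives two opposite arrows, which form a $2$-cycle. We extend each representation of $\Theta$ by zero at the marked points. As in \cite{Go}, we take the potential
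$$
W=\sum(\text{upward triangles})-\sum(\text{downward triangles})-\sum(\text{these $2$-cycles}).
$$
A representation is a critical point of ${\rm tr}\,W$ exactly when it satisfies the following relations.
\begin{enumerate}
\item[(J1)] In each triangle, $\alpha_i\alpha_j=\alpha_j\alpha_i$ at every vertex where both $\alpha_i$ and $\alpha_j$ start.
\item[(J2)] Consider a small upward triangle adjacent to a side. The path formed by its other two arrows equals the parallel arrow of the neighboring triangle of $\Delta$. If there is no neighboring triangle, this path is zero.
\end{enumerate}

Let $r$ be a segment, and number the corners so that it goes around $v_1$. We attach to $r$ the following data.
$$
\begin{array}{c|ccccc}
 & v(r^-) & v(r^+) & P_r & \text{active arrows} & \text{inactive arrows}\\ \hline
\text{left turn} & (n-1,1,0) & (n-1,0,1) & \alpha_1 & \alpha_1,\alpha_3 & \alpha_2\\
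\text{right turn} & (1,n-1,0) & (1,0,n-1) & \alpha_1^{n-1} & \alpha_1,\alpha_2 & \alpha_3
\end{array}
$$
Here $P_r$ is a path from $v(r^-)$ to $v(r^+)$. Let $M_r$ be the representation of the triangle which has $\BC$ at the lattice points with $1\le\xi_1\le n-1$, and zero elsewhere. Active arrows between these points act by $1$, and inactive arrows act by $0$. Then $M_r$ satisfies (J1), and it is generated at $v(r^-)$.

\begin{lemma}\label{lem:segment}
\begin{enumerate}
\item Let $V$ be a representation of the triangle which satisfies {\rm(J1)} and vanishes at the corners. For each $w\in V_{v(r^-)}$ there is a morphism $M_r\to V$ sending the generator to $w$.
\item The map $p\mapsto h_p-h_{p_r^0}=\frac1n\big(k(p)-k(p_r^0)\big)$ is a bijection from the admissible paths to the dimension vectors of the quotients of $M_r$.
\item If $h$ vanishes at the corners, then $Q(k(p_r^0),h)=n\big(h(v(r^-))-h(v(r^+))\big)$.
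\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a left turn, use the vectors $\alpha_1^j\alpha_3^iw$. By (J1), the arrows $\alpha_1$ and $\alpha_3$ act on them as in $M_r$. They vanish for $i=n-1$, because $\alpha_3^{n-1}w$ lies at the corner $v_2$. The arrow $\alpha_2$ is defined on them for $j\ge1$, and
$$
\alpha_2\alpha_1^j\alpha_3^iw=\alpha_1^{j-1}\alpha_3^i(\alpha_2\alpha_1w)=0,
$$
because $\alpha_2\alpha_1w$ lies at $v_1$. For a right turn, use the vectors $\alpha_2^j\alpha_1^iw$ with $j\le i$. The one at $v_1$ vanishes. Also $\alpha_3\alpha_2^j\alpha_1^iw=\alpha_2^j\alpha_1^i(\alpha_3w)=0$, because $\alpha_3w$ lies at $v_2$.

(2) A subrepresentation is a subset of the support which is closed under the active arrows. Closure under $\alpha_1$ says that it meets each row $\xi_1=j$ in a final interval. Closure under the other active arrow says that the ends of these intervals can be joined by a path moving forward and toward $v_1$. So these subsets are the parts of the support lying to the right of admissible paths.

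(3) By Lemma \ref{lem:form}, the left side is $nQ(h_{p_r^0},h)$. For a left turn, $h_{p_r^0}$ is the indicator function of $v_1$, and the two arrows at $v_1$ give the formula. For a right turn, it is the indicator function of the row $\xi_1=0$. The arrows inside this row give a telescoping sum, which is zero. Each point of the row $\xi_1=1$ has one arrow from the row $\xi_1=0$ and one arrow to it. Their weights are $2$ and $1$ at $v(r^-)$, are $1$ and $2$ at $v(r^+)$, and are equal elsewhere.
\end{proof}

Mark one segment on each component of $K$, so that on isotopic components, orientation disregarded, the marked segments correspond. Let $U$ be the space of tuples $u=(u_i)$ of distinct nonzero complex numbers, indexed by the components of $K$. Put $u_r=u_i$ if $r$ is the marked segment of the $i$-th component, and $u_r=1$ for the other segments.

We define a representation $M(u)$ of $\Theta$. At a vertex $v$ on an edge of $\Delta$, it has a basis $m_x(v)$ indexed by the junctures $x$ on that edge. On a triangle $t$ it is $\bigoplus_{r\subset t}M_r$. The basis vectors of $M_r$ on the two sides met by $r$ are identified with $m_{r^-}(v)$ and with $u_r^{-1}m_{r^+}(v)$. Writing $m_x=m_x(v(x))$, we get
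\begin{equation}\label{eq:relation}
m_{r^+}=u_rP_r\,m_{r^-}.
\end{equation}
The vectors $m_x$ generate $M(u)$.

The representation $M(u)$ also satisfies (J2). To see this, fix a juncture $x$. In the triangle which $K$ enters at $x$, the arrows on the side are active, and they move $m_x(v)$ one step to the right. The two-step paths in the other triangle do the same. The arrows and two-step paths pointing to the left kill $m_x(v)$.

\subsection{The critical locus}

Fix a dimension vector $e:V_\Delta\to\BZ_{\ge0}$. Consider triples $(V,a,b)$ consisting of
\begin{itemize}
\item a representation $V$ of $\Theta$ of dimension $e$, with no relations imposed;
\item vectors $a_x\in V_{v(x)}$, one for each juncture, which together generate $V$;
\item covectors $b_r\in V_{v(r^+)}^*$, one for each segment of $K$.
\end{itemize}
These are the stable representations of a framed quiver, and the group $\prod_v{\rm GL}(V_v)$ acts freely on them. By King \cite{King}, the quotient $N_e$ is a smooth variety, and its map $\rho:N_e\to N_e^{\rm aff}$ to the affine quotient is projective. On $N_e\times U$ define
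$$
f={\rm tr}\,W(V)+\sum_rb_r\big(a_{r^+}-u_rP_r\,a_{r^-}\big),\qquad
Y_e=\Crit(f)\cap\{b=0\}.
$$
The function $f$ is pulled back from $N_e^{\rm aff}\times U$.

\begin{lemma}[critical locus]\label{lem:crit}
\begin{enumerate}
\item The fiber of $Y_e$ over $u$ is the set of quotients of $M(u)$ of dimension $e$, with $a_x$ the image of $m_x$. In particular, $Y_e$ is proper over $U$, and $f$ vanishes on it.
\item The set $Y_e$ is open and closed in $\Crit(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A point with $b=0$ is critical exactly when $V$ satisfies (J1) and (J2) and the $a_x$ satisfy \eqref{eq:relation}. Quotients of $M(u)$ have these properties.

Conversely, at such a point Lemma \ref{lem:segment}(1) gives, for each segment $r$, a morphism from $M_r$ sending $m_{r^-}$ to $a_{r^-}$. By \eqref{eq:relation}, the two morphisms at a juncture $x$ both send $m_x$ to $a_x$. The other vectors $m_x(v)$ are obtained from $m_x$ by moving to the right, so by (J2) the two morphisms agree on them as well. We obtain a morphism $M(u)\to V$, which is onto because the $a_x$ generate $V$. Every cycle in $W$ acts by zero on $M(u)$, so $f=0$ on $Y_e$.

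(2) The equations $\partial f/\partial a_x=0$ and $\partial f/\partial u_i=0$ are linear and homogeneous in $b$, with coefficients depending on $(V,a,u)$. We show that at a point of $Y_e$ their only solution is $b=0$. This is an open condition on the coefficients, so (2) will follow.

Pull $b$ back to $M(u)$. The unknowns are the numbers $\beta(r,y)=b_r\big(m_y(v(r^+))\big)$, where $y$ is a juncture on the same edge as $r^+$. Evaluating $\partial f/\partial a_x$ on $m_y(v(x))$ gives one equation for each ordered pair $(x,y)$ of junctures on a common edge. It has one term for each of the two sides of the edge. Let $r$ and $r'$ be the segments at $x$ and at $y$ on a given side. The term is
$$
\begin{cases}
\beta(r,y)&\text{if }x=r^+,\\
-(u_r/u_{r'})\,\beta(r,r'^{+})&\text{if $x=r^-$ and $r,r'$ go around the same corner},\\
0&\text{if $x=r^-$ and $r,r'$ go around different corners}.
\end{cases}
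$$
Follow the strands through $x$ and $y$ in both directions, for as long as they go around the same corners. This gives a chain of equations. Consecutive equations share one unknown, with nonzero coefficients, and each unknown occurs in some chain. There are three cases.

Suppose that the strands diverge at both ends. They do not cross, so, looking outward, the strand of $x$ is the left one at one of the two ends. There it turns left, and the term on that side is $0$. Starting from this end, the equations force all the unknowns of the chain to vanish in turn.

Suppose that $x\ne y$ and the strands never diverge. A noncontractible simple loop is not a proper power, and it is not freely homotopic to its inverse. So $x$ and $y$ lie on different parallel components $i$ and $j$. Going once around multiplies an unknown by $(u_i/u_j)^{\pm1}$. There is no extra sign, since the direction of turning changes an even number of times. As $u_i\ne u_j$, the unknowns vanish.

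Suppose that $x=y$, on the $i$-th component. The equation $\partial f/\partial u_i=0$ says that $\beta(r,r^+)=0$ for the marked segment $r$. The rest of the chain vanishes with it.
\end{proof}

\subsection{Vanishing cycles}

For a function $f$ on a smooth variety $X$, let $\phi_f$ denote the perverse sheaf of vanishing cycles of $\BQ_X[\dim X]$. It is supported on $\Crit(f)\cap f^{-1}(0)$.

The group $\Pi$ acts on $N_e\times U$ by permuting the $a_x$, the $b_r$ and the $u_i$. It preserves $f$ and acts freely on $U$. So $f$ descends to the smooth variety $(N_e\times U)/\Pi$. Let ${\rm pr}:Y_e/\Pi\to U/\Pi$ be the projection, and put
$$
\cH_e^i=R^{\,i-\dim U}{\rm pr}_*\big(\phi_f|_{Y_e/\Pi}\big).
$$

\begin{lemma}[hard Lefschetz; cf.\ \cite{Da}]\label{lem:HL}
Suppose that all $\cH_e^i$ are local systems. Then there are morphisms $\eta:\cH_e^i\to\cH_e^{i+2}$ such that $\eta^i:\cH_e^{-i}\to\cH_e^i$ is an isomorphism for every $i\ge0$.
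\end{lemma}

\begin{proof}
We work on the quotients by $\Pi$ and keep the names $\rho$ and $Y_e$. Write $f=g\circ\rho$. By the decomposition and relative hard Lefschetz theorems \cite{BBD}, the direct image under $\rho$ of the constant perverse sheaf is $\bigoplus_i\mathcal P^i[-i]$, with each $\mathcal P^i$ perverse. Moreover a relatively ample class $\eta$ gives isomorphisms $\eta^i:\mathcal P^{-i}\to\mathcal P^i$. The vanishing cycle functor of $g$ preserves perverse sheaves and commutes with proper direct image. Hence $R\rho_*\phi_f=\bigoplus_i\mathcal F^i[-i]$, with $\mathcal F^i$ perverse and $\eta^i:\mathcal F^{-i}\cong\mathcal F^i$.

Since the $a_x$ generate $V$, the locus $\{b=0\}$ is cut out by the invariant functions $b_r(Pa_x)$, where $P$ is a path. So it is a union of fibers of $\rho$. By Lemma \ref{lem:crit}(2), the sets $\rho(Y_e)$ and $\rho(\Crit(f)\setminus Y_e)$ are therefore disjoint and closed. The restriction of $\mathcal F^i$ to $\rho(Y_e)$ is thus a direct summand, and hence is perverse.

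The variety $\rho(Y_e)$ is both proper and affine over $U/\Pi$, so it is finite over $U/\Pi$. The direct image of this summand on $U/\Pi$ is therefore perverse. It is the $i$-th perverse cohomology of $R{\rm pr}_*\phi_f$, which by hypothesis is $\cH_e^i[\dim U]$.
\end{proof}

\begin{lemma}[thin case]\label{lem:thin}
Suppose that $\gamma$ is thin and $Y_e\neq\emptyset$. Then $Y_e$ is smooth of pure dimension, $\dim Y_e-\dim U\equiv\dim N_e\pmod2$, and $\phi_f|_{Y_e/\Pi}=\BQ[\dim Y_e]$.
\end{lemma}

\begin{proof}
The vector $e$ is supported where $M(u)$ is. In each triangle met by $\gamma$, all segments of $K$ have the same inactive arrows. Each cycle of $W$ that meets the support of $e$ contains exactly one inactive arrow.

Consider the open subset of $N_e\times U$ on which the $a_x$ generate $V$ under the active arrows alone. It contains $Y_e$. It is the total space of a vector bundle $\mathcal E$, whose fiber coordinates are $b$ and the inactive arrows. The function $f$ is linear on the fibers, so it is the pairing with a section $\sigma$ of $\mathcal E^*$. The zeros of $\sigma$ are the critical points on the zero section. By Lemma \ref{lem:crit}(1), these are exactly the points of $Y_e$.

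If $\sigma$ were not transverse at a zero $y$, a whole line in the fiber $\mathcal E_y$ would be critical. This would contradict Lemma \ref{lem:crit}(2). Hence $Y_e$ is smooth of codimension $2\,{\rm rank}\,\mathcal E$, and in the normal directions $f$ is the nondegenerate pairing on $\mathcal E^*\oplus\mathcal E$. So $\phi_f$ is a rank one local system shifted by $\dim Y_e$. The maximal isotropic subbundle $\mathcal E$ trivializes it. All of this is $\Pi$-equivariant.
\end{proof}

\subsection{Infinite cyclic covers}

Let $\fS'\to\fS$ be a principal $\BZ$-cover, possibly disconnected. Let $\gamma'$ be a lift of $\gamma$ which maps homeomorphically onto $\gamma$. A prime denotes the objects attached to $\gamma'$; the space $U$ and the group $\Pi$ are unchanged. Only finitely many triangles of $\fS'$ play a role, and we replace $\fS'$ by a large finite union of triangles.

\begin{lemma}[cf.\ \cite{LW}]\label{lem:cover}
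If $\gamma$ is not thin, we can choose $\fS'$ and $\gamma'$ so that $\gamma'$ has fewer pairs of segments in a common triangle than $\gamma$.
\end{lemma}

\begin{proof}
If two components share a triangle, put them in different copies of $\fS$ in the trivial cover. Otherwise some component, say $\gamma_1$, visits a triangle twice. Let $\Lambda$ be the subgraph of the dual graph of $\Delta$ traversed by $\gamma_1$. It is connected and has no leaves. It is not a circle, because $\gamma_1$ is not a proper power. So $H^1(\Lambda;\BZ)$ has rank at least two, and it contains a nonzero class vanishing on $\gamma_1$.

Extend a cocycle for this class by zero, and take the associated cover. All components lift. If the lift of $\gamma_1$ met only one triangle over each triangle, it would give a section of the cover over $\Lambda$. This is impossible, since the class is nonzero.
\end{proof}

Label the lifts of each triangle $t$ as $(t,l)$, $l\in\BZ$, compatibly with the deck group, and call $l$ the \emph{level}. For a finitely supported function $k'$ on $V_{\Delta'}$, let $k$ be its sum over the fibers. Put
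$$
d(k')=\frac1{2n^2}\sum_t\sum_{l>l'}Q(k'_{t,l},k'_{t,l'}),\qquad
\Psi(Z^{k'})=q^{d(k')}Z^k,
$$
and extend $\Psi$ linearly.

\begin{lemma}[recursion for the quantum trace]\label{lem:recTr}
We have
$$
\Tr_\Delta\Big(\prod_j\gamma_j[s_{\lambda_j}]\Big)=\Psi\,\Tr_{\Delta'}\Big(\prod_j\gamma'_j[s_{\lambda_j}]\Big).
$$
Moreover $d(k'^{\,0})=0$.
\end{lemma}

\begin{proof}
Put the idempotents in biangles. Order the segments in each triangle of $\Delta'$ arbitrarily. Order those in a triangle of $\Delta$ first by level, and within a level as in $\Delta'$. The diagram in a biangle of $\Delta$ is then the stack of the diagrams in its lifts, so its value is the product of their values. The factor of a triangle $t$ is the product of the factors of the $(t,l)$, in order of decreasing $l$. Proposition \ref{prop:statesum} now gives the first claim.

For the second, apply Lemma \ref{lem:triangle} to the paths $p_r^0,p_{r'}^0$, for all pairs of segments of different levels in a common triangle. The segments are disjoint and the lifts have no detours, so both intersection numbers vanish. The terms $\cC$ from the two sides of each edge cancel.
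\end{proof}

We use hyperbolic localization for vanishing cycles, due to Richarz \cite{Ri}, in the following form given by Descombes \cite{De}. Let $\BC^*$ act on a smooth quasi-projective variety $X$, and let $f$ be invariant. Let $F$ be a component of the fixed locus, with $d_+$ positive and $d_-$ negative normal weights. Let $\iota:F^+\to X$ be the inclusion of its attracting set, and $\tau:F^+\to F$ the limit map. Then
\begin{equation}\label{eq:hyp}
R\tau_!\,\iota^*\phi_f\ \cong\ \phi_{f|_F}[-(d_+-d_-)].
\end{equation}

\begin{lemma}[recursion for the cohomology]\label{lem:recH}
Suppose that every $\cH'^{\,i}_{e'}$ is a local system, and is zero unless $i\equiv\dim N'_{e'}\pmod 2$. Then the same holds for every $\cH_e^i$. Moreover $\cH_e^i$ has a filtration with quotients
$$
\cH'^{\ i-d(k'^{\,0}+ne')}_{e'},
$$
where $e'$ runs over the dimension vectors whose sum over the fibers is $e$.
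\end{lemma}

\begin{proof}
Label the lifts of each vertex of $\Theta$ by levels as well. Each arrow then shifts the level by some integer. Let $\BC^*$ act on that arrow with this weight. Let it act on $a_x$ with weight the level of $v(x')$, where $x'\in K'$ is the lift of $x$. Let it act on $b_r$ with the weight opposite to that of $a_{r^+}$, and trivially on $U$. This action preserves $f$ and commutes with $\Pi$.

The group $\prod_v{\rm GL}(V_v)$ acts freely on stable triples. So a fixed point of $N_e$ carries a unique compatible grading of $V$, which makes it a stable triple for $\Theta'$. The fixed locus is therefore $\bigsqcup_{e'}N'_{e'}\times U$. On it $f$ restricts to $f'$, and $Y_e$ meets it in $\bigsqcup_{e'}Y'_{e'}$.

We compute $d_+-d_-$ when $Y'_{e'}\ne\emptyset$. The weights on $\bigoplus_v{\rm End}(V_v)$ are symmetric, so they contribute nothing. For an arrow $v\to w$ of $t$, the component from the copy of $v$ in $(t,l)$ to the copy of $w$ in $(t,l')$ has weight $l-l'$. So the arrows contribute
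$$
\sum_t\sum_{l>l'}\sum_{v\to w}\big(e'_{t,l}(v)e'_{t,l'}(w)-e'_{t,l}(w)e'_{t,l'}(v)\big)
=\frac12\sum_t\sum_{l>l'}Q(e'_{t,l},e'_{t,l'}).
$$
The equality holds because, in both expressions, the opposite arrows on an internal edge cancel, and $e'$ vanishes on boundary edges.

Let $r\subset t$ be a segment of level $l(r)$. The components of $a_{r^\pm}$ in $(t,l)$ have weight $l(r)-l$, and the component of $b_r$ there has weight $l-l(r)$. Each juncture is an end of two segments, so we count $a_x$ one half for each. Then $a$ and $b$ together contribute
$$
\frac12\sum_t\sum_{r\subset t}\sum_l{\rm sign}(l(r)-l)\,\big(e'_{t,l}(v(r^-))-e'_{t,l}(v(r^+))\big).
$$
By Lemma \ref{lem:segment}(3), this equals
$$
\frac1{2n}\sum_t\sum_{l>l'}\big(Q(k'^{\,0}_{t,l},e'_{t,l'})+Q(e'_{t,l},k'^{\,0}_{t,l'})\big).
$$
Adding the two contributions and using $d(k'^{\,0})=0$, we obtain
$$
d_+-d_-=d(k'^{\,0}+ne').
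$$
This number is congruent modulo $2$ to $d_++d_-=\dim N_e-\dim N'_{e'}$.

Since $Y_e$ is proper over $U$, it is the disjoint union of the attracting sets of the $Y'_{e'}$. Ordering them by the weight of the relatively ample bundle $\bigotimes_v\det V_v$ gives a filtration of $Y_e$ by closed subsets. By Lemma \ref{lem:crit}(2), every critical point attracted to $Y'_{e'}$ lies in $Y_e$. So \eqref{eq:hyp}, applied on the quotient by $\Pi$, computes the direct image with compact supports of $\phi_f$ on each stratum. In degree $i-\dim U$ it is the local system in the statement. All of these vanish unless $i\equiv\dim N_e\pmod2$. The long exact sequences of the filtration therefore break into short exact sequences, and the lemma follows.
\end{proof}

\begin{corollary}\label{cor:local}
Each $\cH_e^i$ is a local system, and is zero unless $i\equiv\dim N_e\pmod2$. The monodromy of each of its composition factors factors through $\Pi$.
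\end{corollary}

\begin{proof}
We prove the first sentence, and also that the pull-back of $\cH_e^i$ to $U$ is an iterated extension of constant sheaves. These claims can be checked on $U$, so we may take $\gamma=K$ and $\Pi=1$.

If $K$ is thin, then $M(u)$ has dimension at most one at each vertex. So $Y_e$ is empty or maps homeomorphically to $U$, and Lemma \ref{lem:thin} gives the claims. The general case follows by induction from Lemmas \ref{lem:cover} and \ref{lem:recH}.

Thus the normal subgroup $\pi_1(U)$ of $\pi_1(U/\Pi)$ acts unipotently. It has nonzero invariants in each composition factor, and hence acts trivially on it.
\end{proof}

\subsection{End of the proof of strong positivity}

Let $S^\lambda$ be the irreducible representation of $\Pi$ given by $\lambda=(\lambda_1,\dots,\lambda_c)$. Let $[\cH_e^i:S^\lambda]$ be its multiplicity as a composition factor. Put
$$
\Phi_\gamma(s_{\lambda_1},\dots,s_{\lambda_c})=\sum_e\sum_i\,[\cH_e^i:S^\lambda]\,q^i\,Z^{k^0+ne}.
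$$
By Corollary \ref{cor:local} and Lemma \ref{lem:HL}, for fixed $e$ the multiplicities vanish for one parity of $i$. They are also symmetric under $i\mapsto-i$, and they do not decrease from $i$ to $i+2$ when $i<0$. So each coefficient of $\Phi_\gamma$ is a sum of quantum integers of one parity. Theorem \ref{thm:positivity} therefore follows from Theorem \ref{thm:main} and the next proposition.

\begin{proposition}[cohomological formula]\label{prop:formula}
We have
$$
\Tr_\Delta\Big(\prod_j\gamma_j[s_{\lambda_j}]\Big)=\Phi_\gamma(s_{\lambda_1},\dots,s_{\lambda_c}).
$$
\end{proposition}

We need one more computation. Let $\gamma$ be a single thin loop with consecutive segments $r_1,\dots,r_l$. Let $A_s$ be the $n\times n$ matrix whose $(i,j)$ entry is $\sum Z^{k(p)}$, summed over the admissible paths for $r_s$ from state $i$ to state $j$. Let $A$ be the product $A_1\cdots A_l$ at $\hq=1$. The next lemma is a Lindstr\"om-Gessel-Viennot cancellation, of the kind used in \cite[Appendix B]{LY}.

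\begin{lemma}\label{lem:LGV}
For a thin loop $\gamma$, the element $\Tr_\Delta(\gamma[s_{(1^m)}])$ is a sum of distinct monomials $Z^k$, each with coefficient $1$. At $\hq=1$ it equals ${\rm tr}\bigwedge^mA$.
\end{lemma}

\begin{proof}
In each triangle, order the $m$ copies so that the elevation decreases from left to right. The triangle then contributes the matrix with entries $(A_s)_{i_1j_1}\cdots(A_s)_{i_mj_m}$. By isotopy invariance, this matrix commutes with $R$ acting on adjacent factors. So it preserves the image of the antisymmetrizer, which has the basis
$$
\sum_{\sigma\in S_m}(-q)^{\ell(\sigma)}(i_{\sigma(1)},\dots,i_{\sigma(m)}),\qquad I=\{i_1<\dots<i_m\}.
$$
Its entries in this basis are
$$
\sum_\sigma(-q)^{\ell(\sigma)}(A_s)_{i_{\sigma(1)}j_1}\cdots(A_s)_{i_{\sigma(m)}j_m},\qquad j_1<\dots<j_m ,
$$
and the state sum is the trace of the product of these restricted matrices.

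Such an entry is a sum over families of paths $(p_1,\dots,p_m)$. By the proof of Lemma \ref{lem:triangle}, a family has the coefficient
$$
(-q)^{\ell(\sigma)}\,q^{\sum_{a<b}\la\til p_a,\til p_b\ra},
$$
where $\til p_a$ is the lift of $p_a$ to $\til\Gamma$. As in Lemma \ref{lem:form}, each pairing is a sum of local terms at the common vertices of the two paths.

Order the vertices of $\Gamma$ so that all admissible paths are increasing. If the family is not disjoint, take the first vertex shared by two paths. Exactly two paths merge there, it is the center of an upward triangle, and by planarity their initial states are consecutive in $I$. Exchange their initial portions. This is an involution, and it changes only the local term at that vertex. By \eqref{eq:half}, that term is $\frac12$ if the higher path comes from the left, and $-\frac12$ otherwise. In the second case $\ell(\sigma)$ is greater by one. Since $q^{1/2}+(-q)q^{-1/2}=0$, the two families cancel.

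Only the disjoint families remain, each with coefficient $1$. Hence the quantum trace is a sum over families of $m$ disjoint closed paths. By \eqref{eq:prym}, the exponent of the monomial determines the union of the paths, so the monomials are distinct. At $\hq=1$ the restricted matrices are the $\bigwedge^mA_s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:formula}]
By Lemma \ref{lem:recH} and Corollary \ref{cor:local}, we have $\Phi_\gamma=\Psi\,\Phi_{\gamma'}$. By Lemmas \ref{lem:recTr} and \ref{lem:cover} and induction, we may therefore assume that $\gamma$ is thin.

In that case, by Lemma \ref{lem:thin} and proper base change, the stalks of the $\cH_e^i$ are the shifted cohomology groups of the fibers $Y_{e,u}$. By Corollary \ref{cor:local}, these fibers have no odd cohomology. Each fiber is a product over the components of $\gamma$. So $\Phi_\gamma=\prod_j\Phi_{\gamma_j}$ by the K\"unneth formula, and we may assume that $\gamma$ is a single thin loop. Extend $\Phi=\Phi_\gamma$ linearly to all symmetric functions.

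\emph{Step 1: $\Phi$ is a ring homomorphism.} Let $\gamma_1,\gamma_2$ be parallel copies of $\gamma$. Restriction from $S_{m_1+m_2}$ to $S_{m_1}\times S_{m_2}$ is given by the Littlewood-Richardson coefficients. Hence $\Phi(s_\lambda s_\nu)=\Phi_{\gamma_1\cup\gamma_2}(s_\lambda,s_\nu)$. Lift $\gamma_1$ and $\gamma_2$ to levels $1$ and $0$ of the trivial cover. This lift is thin, so its series $\Phi$ is a product. The map $\Psi$ sends the product of $Z^{k_1}$ at level $1$ and $Z^{k_2}$ at level $0$ to $Z^{k_1}Z^{k_2}$. Therefore $\Phi(s_\lambda s_\nu)=\Phi(s_\lambda)\Phi(s_\nu)$.

\emph{Step 2: for the power sum $\mathsf p_m$, we have $\Phi(\mathsf p_m)={\rm tr}(A^m)$ at $\hq=1$.} We have $\mathsf p_m=\sum_\lambda\chi^\lambda(w)s_\lambda$, where $w$ is an $m$-cycle. So at $\hq=1$ the coefficient of $Z^{k^0+ne}$ in $\Phi(\mathsf p_m)$ is the trace on $H^*(Y_{e,u})$ of any loop in $U/S_m$ lying over $w$.

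Take $u=(\zeta,\zeta^2,\dots,\zeta^m)$ with $\zeta=\exp(2\pi{\rm i}/m)$. The representation $M(u)$ has $\BC^m$ at each vertex of its support, and it is glued by the matrix ${\rm diag}(u)$. Multiplying $u$ by a scalar only rescales some arrows, so it does not change the subrepresentations. The family is thus constant along the path $\theta\mapsto\exp(2\pi{\rm i}\theta/m)\,u$, $0\le\theta\le1$, which ends at a cyclic shift of $u$. The monodromy of the resulting loop is therefore induced by a cyclic permutation matrix $w$, acting on each $\BC^m$ and hence on $Y_{e,u}$.

This automorphism has finite order, and $Y_{e,u}$ is compact with no odd cohomology. So its trace is the Euler characteristic of its fixed locus. A fixed point is a subrepresentation spanned by eigenvectors of $w$. The matrix ${\rm diag}(u)$ permutes these eigenvectors cyclically. In this basis, then, $M(u)$ is glued from copies of the $M_r$ along the $m$-fold cyclic cover of $\gamma$. By Lemma \ref{lem:segment}(2), the fixed points are the closed admissible paths along this cover with total exponent $k^0+ne$. Their number is the coefficient of $Z^{k^0+ne}$ in ${\rm tr}(A^m)$.

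\emph{Step 3.} By Steps 1 and 2 and Newton's identities, $\Phi(s_{(1^m)})={\rm tr}\bigwedge^mA$ at $\hq=1$. By Lemma \ref{lem:LGV}, each coefficient of $\Phi(s_{(1^m)})$ thus takes the value $0$ or $1$ at $\hq=1$. A sum of quantum integers with one of these values is the constant $0$ or $1$. Hence
$$
\Phi(s_{(1^m)})=\Tr_\Delta(\gamma[s_{(1^m)}]).
$$
Both $\Phi$ and $\Tr_\Delta(\gamma[\,\cdot\,])$ are ring homomorphisms, and the $s_{(1^m)}$ generate the ring of symmetric functions. So the two maps agree. This proves the proposition, and with it Theorem \ref{thm:positivity}.
\end{proof}

\end{document}
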